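\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\vep}{\varepsilon}

\begin{document}

\title[Spectral measures of the Fibonacci Hamiltonian]{Exact dimension of the spectral measures of the Fibonacci Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every coupling and almost every phase, the spectral measures of the Fibonacci Hamiltonian are exact dimensional. Their dimension is the dimension of the density of states multiplied by the information dimension of the solutions, and the second factor lies strictly between zero and one. We also prove that the dimension tends to one at weak coupling, uniformly over all phases. The proofs use a quenched thermodynamic formalism on a cone of quadratic forms, with the orbit of the trace map as the environment.
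\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Fibonacci Hamiltonian was proposed in the early eighties \cite{KKT,OPRSS} and is the standard model of a one-dimensional quasicrystal. Its spectrum is a Cantor set of zero length, and its spectral measures are singular continuous \cite{Su87,Su89,BIST,DL}. The basic tool is a polynomial map, the trace map, which is uniformly hyperbolic at every coupling \cite{Cas,DG09,Can}.

\smallskip
The quantities that do not depend on the phase are well understood. Damanik and Gorodetski \cite{DG12} proved that at weak coupling the density of states is exact dimensional, with dimension tending to one. Damanik, Gorodetski and Yessen \cite{DGY} treated all couplings. They expressed the dimensions of the spectrum and of the density of states through the trace map, and showed that the second is strictly smaller. Cao and Qu \cite{CQ} obtained dimension formulas for almost every Sturmian frequency at large coupling.

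\smallskip
Much less is known about the spectral measures of an individual operator, of which the density of states is only the average. Jitomirskaya and Last \cite{JL}, and Damanik, Killip and Lenz \cite{DKL} for all phases, proved that their dimension is positive; see also \cite{KKL}, and \cite{JZ} for Liouville frequencies. These lower bounds come from estimates that are uniform in the energy, and they do not approach one at weak coupling. The problem of obtaining results for spectral measures comparable to those for the density of states is raised in \cite{DEG}. To our knowledge, neither the existence of their local dimension nor its weak coupling limit was known. In the physics literature, Mac\'e, Jagannathan and Pi\'echon \cite{MJP} related the dimensions of local spectral measures to those of the wave functions by perturbation theory at strong modulation.

\smallskip
The difficulty is that traces do not see the phase. The mass that a spectral measure gives to an interval depends on the size of the solutions at one site. That size is given by a product of matrices, selected by the phase, which need not be uniformly hyperbolic.

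\smallskip
We deal with it by a quenched cone argument, loosely analogous to the work of Stadlbauer, Suzuki and Varandas \cite{SSV} on random non-uniformly expanding maps. They ask for contraction only after summing over the inverse branches. The aperture of their invariant cones then solves an affine recursion $\kappa\circ\theta=\alpha\kappa+\beta+1$, and is finite although individual branches may expand. In our setting the environment is an orbit of the trace map, the branches are the sub-blocks of a Fibonacci word, and the cone consists of non-negative quadratic forms. No single branch contracts this cone, but the sum over branches does. An affine recursion of the same kind shows that all solutions have the same entropy up to a bounded error. In summary, we obtain:
\begin{itemize}
\item[$\circ$] exact dimensionality, for every coupling and almost every phase;
\item[$\circ$] a product formula for the dimension;
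\item[$\circ$] a strict drop from the dimension of the density of states;
\item[$\circ$] the weak coupling limit, for every phase.
\end{itemize}

Section~\ref{s.main} contains the statements, and Section~\ref{s.example} an example that is needed for the strict drop. Section~\ref{s.prelim} recalls known facts and bounds spectral measures in terms of solutions. The cone estimates are in Section~\ref{s.cones}, and typical energies are described in Section~\ref{s.typical}. The two theorems are proved in Sections~\ref{s.A} and~\ref{s.B}.

\section{Setting and statement of the main results}\label{s.main}

\subsection*{The operator and the trace map}

Let $\varphi=(1+\sqrt5)/2$ and $\alpha=1/\varphi$. For a coupling $\lambda>0$ and a phase $\theta\in\R/\Z$, define on $\ell^2(\Z)$
\[
(H_\theta u)(j)=u(j+1)+u(j-1)+\lambda\,\omega_\theta(j)u(j),\qquad
\omega_\theta(j)=\mathbf 1_{[1-\alpha,1)}(j\alpha+\theta \bmod 1).
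\]
The spectrum $\Sigma$ does not depend on $\theta$. Let $\mu_\theta$ be the spectral measure of $\delta_0$. The density of states is $\nu=\int\mu_\theta\,d\theta$.

The lower and upper local dimensions of a measure $\mu$ at $E$ are the lower and upper limits of $\log\mu([E-r,E+r])/\log r$ as $r\to0$. The measure is \emph{exact dimensional} if both equal the same constant $\mu$-almost everywhere. This holds for $\nu$ by \cite{DGY}, and we denote its dimension by $d(\lambda)$.

Define words by $s_0=0$, $s_1=1$ and $s_{n+1}=s_ns_{n-1}$, and let $q_n\asymp\varphi^n$ be the length of $s_n$. For $n\geqslant1$, the word $\omega_0(1)\dots\omega_0(q_n)$ is $s_n$. The transfer matrices across these words at energy $E$ are
\[
M_0=\begin{pmatrix}E&-1\\1&0\end{pmatrix},\qquad
M_1=\begin{pmatrix}E-\lambda&-1\\1&0\end{pmatrix},\qquad M_{n+1}=M_{n-1}M_n .
\]
Put $x_n=\tr M_n$, $x_{-1}=2$ and $p_n=p_n(E)=(x_{n+1},x_n,x_{n-1})$. Then $p_{n+1}=T(p_n)$, where $T(x,y,z)=(xy-z,x,y)$ is the trace map. The points $p_n$ lie on the invariant surface
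\[
\cS_\lambda=\{x^2+y^2+z^2-xyz-4=\lambda^2\}.
\]
By the Fricke identity, this says that $\det(M_{n-1}M_n-M_nM_{n-1})=-\lambda^2$.

For $k\geqslant1$, the word $s_{k+N}$ is a concatenation of $q_{N+1}$ \emph{blocks} of type $a=s_k$ or $b=s_{k-1}$. We call this its \emph{$k$-partition}. The pattern of types is a Fibonacci word that does not depend on $k$, and it begins with $abaababa$ when $N\geqslant4$. With $U=M_{k-1}$ and $V=M_k$, the transfer matrix $P_i$ across the first $i-1$ blocks is a fixed word in $U$ and $V$:
\begin{equation}\label{e.prefix}
\begin{gathered}
P_1=I,\quad P_2=V,\quad P_3=UV,\quad P_4=VUV,\\
P_5=V^2UV,\quad P_6=UP_5,\quad P_7=VUP_5,\quad\dots
\end{gathered}
\end{equation}

\subsection*{Statement of the main results}

For a real function $u$ that does not vanish identically on a finite set $B$, let $\Ent(u;B)$ be the Shannon entropy of the probability vector $\big(u(j)^2/\sum_Bu^2\big)_{j\in B}$.

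\begin{maintheorem}\label{t.A}
For every $\lambda>0$ there is a number $D(\lambda)$ with $0<D(\lambda)<1$ such that:
\begin{enumerate}
\item for $\nu$-almost every $E$ and every non-zero real solution of $H_0u=Eu$,
\[
\lim_{n\to\infty}\frac{\Ent(u;[1,q_n])}{\log q_n}=D(\lambda);
\]
\item for Lebesgue almost every $\theta$, every non-zero spectral measure of $H_\theta$ is exact dimensional, with dimension $D(\lambda)\,d(\lambda)$.
\end{enumerate}
\end{maintheorem}

Together with \cite{DGY}, this gives $0<\dim\mu_\theta<\dim\nu<\dim_H\Sigma$ for every coupling and almost every phase. We do not obtain a closed formula for $D(\lambda)$, and we do not claim exact dimensionality at every phase. The next result does hold at every phase.

\begin{maintheorem}\label{t.B}
For every $\vep>0$ there is $\lambda_0>0$ with the following property. If $0<\lambda<\lambda_0$ and $\theta$ is any phase, then every spectral measure of $H_\theta$ has lower local dimension at least $1-\vep$ almost everywhere.
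\end{maintheorem}

The exceptional energies cannot be dispensed with, since the optimal H\"older exponent of $\nu$ tends to $1/2$ as $\lambda\to0$ \cite{DGY}.

The Guarneri--Combes--Last bound \cite[Theorem 6.1]{Last} says that if the spectral measure of $\psi\neq0$ vanishes on sets of zero $s$-dimensional Hausdorff measure, then the time-averaged $p$-th moment of position grows at least like $t^{ps}$. Theorem~\ref{t.B} therefore gives almost ballistic transport for all moments.

\begin{maincorollary}
For every $\vep>0$ and all sufficiently small $\lambda$, the following holds for every $\theta$, every $\psi\neq0$ and every $p>0$:
\[
\liminf_{t\to\infty}\frac1{p\log t}\,\log\Big(\frac1t\int_0^t\sum_j|j|^p\,\big|\langle\delta_j,e^{-i\tau H_\theta}\psi\rangle\big|^2d\tau\Big)\geqslant1-\vep .
\]
\end{maincorollary}

Every spectral measure of $H_\theta$ is absolutely continuous with respect to $\mu_\theta+\mu_{\theta+\alpha}$. By the differentiation theorem for measures, it is enough to prove both theorems for $\mu_\theta$.

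\subsection*{Overview of the arguments}

To each energy $E$ we attach a probability vector $w_n(E,\cdot)$ on the sites of $s_n$, which records where the solutions live, and an interval $I_n(E)$ of energies on which the solutions change little. If the origin is the $j$-th site of a copy of $s_n$, then $\mu_\theta(I_n(E))\leqslant18\,w_n(E,j)$. This is the only spectral estimate we use.

The cone argument shows that $-\log w_n(E,j)$ concentrates around the entropy of $w_n(E,\cdot)$, for every $E\in\Sigma$. That entropy and the logarithm of the length of $I_n(E)$ are approximately Birkhoff sums for the trace map. Since the trace map has a unique measure of maximal entropy, they have the same growth rates for most of the intervals. A counting argument then yields both bounds on the local dimension.

Unless stated otherwise, the constants $C,c>0$ and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $\lambda$.

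\section{An example}\label{s.example}

The point $p_*=(\sqrt{4+\lambda^2},0,0)\in\cS_\lambda$ is periodic for $T$. It corresponds to the self-similar wave functions of Kohmoto, Sutherland and Tang \cite{KST}. We check that these are far from flat, at every coupling.

Let $U,V\in SL_2(\R)$ be antidiagonal, with $\tr UV=\sqrt{4+\lambda^2}$. Then $U^2=V^2=-I$, and $UV$ is diagonal with eigenvalues $\gamma^{\pm1}$, where $\gamma>1$. Let $e_1,e_2$ be the standard basis.

\begin{lemma}\label{l.example}
For $l=1,2$, as $N\to\infty$ along the multiples of $6$,
\[
\sum_{i=1}^{q_{N+1}}|P_ie_l|\ \Big/\ \Big(q_{N+1}\sum_{i=1}^{q_{N+1}}|P_ie_l|^2\Big)^{1/2}\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Starting from $U,V$, the recursion $M_{n+1}=M_{n-1}M_n$ produces $UV$, $VUV$, $V$, $-VU$, $U$, $V$. So it has period six. For $N=6r$, a block is reached by choosing a sub-block $r$ times, six levels down each time. The matrix $P_i$ is the product of the $r$ corresponding matrices \eqref{e.prefix}.

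Each of these factors permutes the two axes. Form a graph whose vertices are the four pairs (type, axis). Each choice of a sub-block, with matrix $P$, gives an edge from (type of the block, axis of $e_l$) to (type of the sub-block, axis of $Pe_l$), of weight $|Pe_l|^t$. By \eqref{e.prefix}, both types occur with both permutations among the first five sub-blocks. Hence the $4\times4$ matrix of weights is positive, and
\[
Z_l(t):=\sum_i|P_ie_l|^t\asymp\rho(t)^r
\]
for each fixed $t$, where $\rho(t)$ is its Perron eigenvalue. The function $\log\rho$ is convex and real analytic. It is even, because $|P_ie_1||P_ie_2|=1$ gives $Z_1(t)=Z_2(-t)$. It is unbounded, because $P_3=UV$ gives $\rho(t)\geqslant\gamma^{|t|}$. So it is not affine on any interval, and $\rho(1)^2<\rho(0)\rho(2)$.
\end{proof}

\section{Preliminaries}\label{s.prelim}

\subsection{Known facts}

We use the following results.
\begin{enumerate}
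\item[(F1)] If $E\in\Sigma$, then $|x_n|\leqslant2+\lambda$ and $\min(|x_n|,|x_{n+1}|)\leqslant2$ for all $n$ \cite{Su87,BIST}.
\item[(F2)] The set $\Lambda$ of points of $\cS_\lambda$ with bounded full orbit is a transitive locally maximal hyperbolic set of topological entropy $\log\varphi$ \cite{Cas,DG09,Can,DGY}. Hence it has a unique measure of maximal entropy $m$, and the support of $m$ is $\Lambda$.
\item[(F3)] For every $\theta$ and $n\geqslant1$, the sequence $\omega_\theta$ is a concatenation of words $s_n$ and $s_{n-1}$ in which each $s_{n-1}$ is followed by $s_n$ \cite{DL}.
\end{enumerate}
The words $s_ns_{n-1}$ and $s_{n-1}s_n$ differ only by the exchange of their last two letters. For $n\geqslant3$, both begin with $s_n$. So, by (F3), the origin lies in a copy of $s_n$ in $\omega_\theta$. Let $j_n(\theta)\in[1,q_n]$ be its smallest possible position in such a copy. The phases with a prescribed word on $q$ consecutive sites form an interval, whose length is $O(1/q)$ by the three-distance theorem. Therefore
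\begin{equation}\label{e.phase}
\Leb\{\theta:j_n(\theta)=j\}\lesssim1/q_n\qquad\text{for every }j .
\end{equation}

\subsection{Normal forms}\label{ss.normal}

Let $U,V\in SL_2(\R)$ have traces $p=(x,y,z)=(\tr UV,\tr V,\tr U)\in\cS_\lambda$. Choose a basis in which $UV-VU=\operatorname{diag}(\lambda,-\lambda)$. The product of this matrix with $U$ or with $V$ has trace zero. Hence
\[
U=\begin{pmatrix}z/2&\beta_1\\ \gamma_1&z/2\end{pmatrix},\qquad
V=\begin{pmatrix}y/2&\beta_2\\ \gamma_2&y/2\end{pmatrix},
\]
where
\[
\beta_1\gamma_1=\tfrac{z^2}4-1,\qquad \beta_2\gamma_2=\tfrac{y^2}4-1,\qquad
\beta_1\gamma_2-\beta_2\gamma_1=\lambda,\qquad \beta_1\gamma_2+\beta_2\gamma_1=x-\tfrac{yz}2 .
\]
For every $p\in\cS_\lambda$ these equations determine a matrix $(\beta_i\gamma_j)$ of rank one. A diagonal conjugation makes $\beta_1^2+\beta_2^2=\gamma_1^2+\gamma_2^2$. The resulting pair $(U_p,V_p)$ is unique up to conjugation by $\operatorname{diag}(1,-1)$, and is continuous in $p$ up to this conjugation.

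Evaluate the words $P_i$, $1\leqslant i\leqslant q_{N+1}$, at $(U_p,V_p)$ and put
\begin{equation}\label{e.model}
\begin{gathered}
R_N(p)=\sum_iP_i^{\mathsf T}P_i,\qquad \pi_i(p)=\tfrac12\tr\big(R_N(p)^{-1}P_i^{\mathsf T}P_i\big),\\
A_N(p)=\tfrac12\log\det R_N(p),\qquad F_N(p)=-\sum_i\pi_i(p)\log\pi_i(p).
\end{gathered}
\end{equation}
Then $(\pi_i(p))_i$ is a probability vector, and $\pi_i$, $A_N$, $F_N$ are continuous on $\cS_\lambda$. Weights of this kind go back to Kusuoka \cite{Kus}.

\subsection{A local bound for spectral measures}

Place $s_n$ on the sites $1,\dots,q_n$. For $v\in\R^2$, let $u_v$ be the solution at energy $E$ with $(u(1),u(0))=v$. Norms of solutions are taken in $\ell^2([1,q_n])$. Define
\[
Q_n(v)=\|u_v\|^2,\qquad \Delta_n=\sqrt{\det Q_n},\qquad
w_n(E,j)=\tfrac12\max_{v\neq0}\frac{u_v(j)^2}{\|u_v\|^2}.
\]
Writing $(Q\circ M)(v)=Q(Mv)$, we have
\begin{equation}\label{e.rec}
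Q_{n+1}=Q_n+Q_{n-1}\circ M_n .
\end{equation}
Since $\Delta_2=1$, Minkowski's determinant inequality gives $\Delta_n\gtrsim q_n$ for $n\geqslant2$. If $f_1,f_2$ are orthonormal solutions, then $w_n(E,j)=\frac12(f_1(j)^2+f_2(j)^2)$. So $w_n(E,\cdot)$ is a probability vector. Finally, put
\[
I_n(E)=\{E'\in\R:|E'-E|\leqslant1/(8\Delta_n(E))\}.
\]
This energy scale is the one used in subordinacy theory \cite{JL,KKL}. Let $J$ denote the rotation by $\pi/2$.

\begin{lemma}\label{l.local}
Let $E\in\R$ and $n\geqslant3$.
\begin{enumerate}
\item If $E'\in I_n(E)$, then $\Delta_n(E')\asymp\Delta_n(E)$ and $w_n(E',j)\asymp w_n(E,j)$ for all $j$.
\item Use a unimodular basis in which $Q_n=\Delta_n|\cdot|^2$ at $E$. For complex $E'$ with $|E'-E|\leqslant1/(8\Delta_n)$ we have $M_n(E')=M_n(E)(I+\Xi(E'))$, where $\|\Xi\|\leqslant1$, $\Xi(E)=0$ and $\Xi'(E)=\pm\Delta_nJ$.
\item For every $\theta$, $\ \mu_\theta(I_n(E))\leqslant18\,w_n(E,j_n(\theta))$.
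\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Delta=\Delta_n(E)$ and $w=w_n(E,\cdot)$. The basis in (2) gives orthogonal solutions $u_1,u_2$ of squared norm $\Delta$ and Wronskian $\pm1$. Let $u,u'$ be solutions at $E,E'$ with the same initial data. Variation of constants gives
\begin{equation}\label{e.voc}
u'(j)-u(j)=\pm(E'-E)\sum_{i=1}^{j-1}\big(u_1(j)u_2(i)-u_2(j)u_1(i)\big)u'(i).
\end{equation}
The squares of the kernel, summed over $1\leqslant i\leqslant q_n$, add up to $2\Delta^2w(j)$. With $\delta=|E'-E|\Delta\leqslant1/4$ we obtain
\[
|u'(j)-u(j)|\leqslant\delta\sqrt{2w(j)}\,\|u'\|,\qquad \|u'-u\|\leqslant\sqrt2\,\delta\|u'\|,\qquad |u'(j)|^2\leqslant8w(j)\|u'\|^2 .
\]
If $\delta\leqslant1/8$, then $Q_n(E')\asymp Q_n(E)$ and $\Delta_n(E')\leqslant2\Delta$. So the roles of $E$ and $E'$ may be exchanged, and (1) follows.

At the sites $q_n$ and $q_n+1$, formula \eqref{e.voc} says that $u'$ agrees with
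\[
u\pm(E'-E)\Big(u_1\sum_{i\leqslant q_n}u_2(i)u'(i)-u_2\sum_{i\leqslant q_n}u_1(i)u'(i)\Big).
\]
Taking $u=u_1$ and $u=u_2$, and using $\|u'\|\leqslant2\sqrt\Delta$, gives (2).

For (3), let $\Pi$ be the orthogonal projection onto the two-dimensional space of solutions at $E$, restricted to the copy of $s_n$ that contains the origin. Put $j=j_n(\theta)$. Any solution $\psi$ of $H_\theta\psi=E'\psi$ with $E'\in I_n(E)$ satisfies $\|\Pi\psi\|^2\geqslant\frac{31}{32}\|\psi\|^2$ on this copy. Hence $\psi(0)^2\leqslant9w(j)\|\Pi\psi\|^2$. The eigenfunction expansion writes the kernel of $\mathbf 1_{I_n(E)}(H_\theta)$ as an integral, against a positive measure, of kernels $\psi\otimes\psi$ with such $\psi$. Therefore
\[
\mu_\theta(I_n(E))\leqslant9w(j)\tr\big(\Pi\,\mathbf 1_{I_n(E)}(H_\theta)\,\Pi\big)\leqslant18w(j).\qedhere
\]
\end{proof}

Integrating (3) with the help of \eqref{e.phase} gives
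\begin{equation}\label{e.dos}
\nu(I_n(E))\lesssim1/q_n .
\end{equation}

\section{Cones of quadratic forms and the entropy of solutions}\label{s.cones}

In this section $E\in\Sigma$, and all estimates are uniform in $E$.

\subsection{Adapted metrics}

The first lemma is a Cayley--Hamilton argument of the kind used in \cite{DKL}.

\begin{lemma}\label{l.adapted}
For $n\geqslant6$ we have $Q_{n-1}\asymp Q_n$, and the matrices $M_{n-1}^{\pm1}$, $M_n^{\pm1}$ have bounded norm with respect to $Q_n$. The constants are uniform for $0<\lambda\leqslant1$.
\end{lemma}

\begin{proof}
Let $k\geqslant3$ and $G=Q_k+Q_k\circ M_k$. The traces are bounded by (F1), so $M_k^2=x_kM_k-I$ gives $G\circ M_k\lesssim G$.

Solutions with the same initial data on $s_{k-1}s_k$ and on $s_ks_{k-1}$ agree except at the last site. There they differ by $\pm\lambda$ times the preceding value. Hence
\[
Q_k\circ M_{k-1}\leqslant Q_{k-1}+Q_k\circ M_{k-1}\lesssim Q_{k+1}\leqslant G .
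\]
It follows that $Q_k\circ M_{k-1}M_k\lesssim G\circ M_k\lesssim G$. The identity
\[
M_kM_{k-1}=-M_{k-1}M_k+x_kM_{k-1}+x_{k-1}M_k+(x_{k+1}-x_kx_{k-1})I
\]
now gives $Q_k\circ M_kM_{k-1}\lesssim G$. Thus $G\circ M_{k-1}\lesssim G$.

Next, $Q_{k+2}=Q_{k+1}+Q_k\circ M_{k-1}M_k\lesssim G$. Also $Q_{k+2}\geqslant G$, because $s_{k+2}$ begins with $s_ks_k$. So $M_{k-1}$ and $M_k$ are bounded with respect to $Q_{k+2}$, and so are $M_{k+1}$ and $M_{k+2}$. By \eqref{e.rec}, $Q_{k+2}\leqslant Q_{k+3}\lesssim Q_{k+2}$. Finally, a matrix in $SL_2(\R)$ has the same norm as its inverse.
\end{proof}

In particular, for $k\geqslant7$, when $s_k$ is split as $s_{k-1}s_{k-2}$,
\begin{equation}\label{e.share}
\text{each part carries a share at least $c$ of the squared norm of any solution.}
\end{equation}

Each map $R\mapsto R\circ P_i$ is an automorphism of the cone of non-negative forms. The next lemma shows that their sum sends this cone to a subcone of bounded aperture. Put $\|R\|_Q=\max R/Q$.

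\begin{lemma}\label{l.spread}
Let $k\geqslant6$ and let $R\geqslant0$ be a quadratic form. For either type $a$ or $b$,
\[
\sum_iR\circ P_i\geqslant c\,\|R\|_{Q_k}\,Q_k ,
\]
where $i$ runs over the blocks of that type among the first seven.
\end{lemma}

\begin{proof}
In a $Q_k$-orthonormal basis, $(U,V)=(M_{k-1},M_k)$ lies in a compact set of pairs with $\det(UV-VU)=-\lambda^2$. By compactness, it suffices to show that the sum is positive definite for such a pair and $R\neq0$.

If it vanishes at $v\neq0$, all the vectors $P_iv$ lie on the line $\ker R$. For type $a$, the indices $1,3,4$ show that $UV$ and $V$ preserve this line. For type $b$, the indices $2,5,7$ show that $V^2U$ and $VU$ preserve it. In both cases $U$ and $V$ have a common eigenvector, which contradicts $\lambda\neq0$.
\end{proof}

For a set of sites $B$, write $w_n(B)=\sum_{j\in B}w_n(E,j)$.

\begin{lemma}\label{l.model}
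Let $k\geqslant6$ and $N\geqslant1$, and let $B_i$ be the blocks of the $k$-partition of $s_{k+N}$. With constants independent of $N$,
\[
\log\Delta_{k+N}-\log\Delta_k=A_N(p_k)+O(1),\qquad w_{k+N}(B_i)\asymp\pi_i(p_k).
\]
\end{lemma}

\begin{proof}
Use a basis of determinant $\pm1$ in which $(M_{k-1},M_k)$ is in normal form. These matrices are then bounded, by (F1). Lemma~\ref{l.spread} with $R=|\cdot|^2$ gives $R\gtrsim\|R\|_{Q_k}Q_k$. So $R$ and $Q_k$ are proportional up to a bounded factor, and $Q_{k-1}\asymp Q_k\asymp\Delta_k|\cdot|^2$.

Let $Q_{(i)}$ be $Q_k$ or $Q_{k-1}$, according to the type of $B_i$. Then
\[
Q_{k+N}=\sum_iQ_{(i)}\circ P_i\asymp\Delta_kR_N(p_k),\qquad
w_{k+N}(B_i)=\tfrac12\tr\big(Q_{k+N}^{-1}P_i^{\mathsf T}Q_{(i)}P_i\big).
\]
Both claims follow from \eqref{e.model}.
\end{proof}

\subsection{The recursion for the aperture}

Let $S_n=S_n(E)$ be the entropy of $w_n(E,\cdot)$.

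\begin{proposition}\label{p.aperture}
For $n\geqslant6$, every non-zero solution on $s_n$ or on $s_{n-1}$ has entropy $S_n+O(1)$. Moreover, $S_{n-1}=S_n+O(1)$.
\end{proposition}

\begin{proof}
We first replace the entropy by a quadratic form. Put
\[
\cE_n(v)=\sum_ju_v(j)^2\log\frac1{w_n(E,j)} .
\]
The probability vector $u_v^2/\|u_v\|^2$ is at most $2w_n$. Its relative entropy with respect to $w_n$ thus lies in $[0,\log2]$, that is,
\begin{equation}\label{e.linear}
0\leqslant\cE_n(v)/Q_n(v)-\Ent(u_v;[1,q_n])\leqslant\log2 .
\end{equation}
Let $[a_n,b_n]$ be the smallest interval containing all values of $\cE_n/Q_n$ and $\cE_{n-1}/Q_{n-1}$. It contains $S_n$, which is the mean of $\cE_n$ over an orthonormal basis, and likewise $S_{n-1}$. It remains to bound the aperture $\kappa_n=b_n-a_n$.

Let $l\in\{n+4,n+5\}$ and consider the $n$-partition of $s_l$, which has at most $13$ blocks. Define $\cE_{(i)}$ in the same way as $Q_{(i)}$. The chain rule for entropy and \eqref{e.linear} give
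\[
\Big|\cE_l-\sum_i\cE_{(i)}\circ P_i\Big|\leqslant CQ_l,\qquad\text{while}\qquad Q_l=\sum_iQ_{(i)}\circ P_i .
\]
Hence $b_{n+5}\leqslant b_n+C$.

The forms $\cE_{(i)}-a_nQ_{(i)}$ are non-negative. For one of the two types, the corresponding form has $Q_n$-norm $\gtrsim\kappa_n$. Lemmas~\ref{l.spread} and~\ref{l.adapted} give
\[
\sum_i(\cE_{(i)}-a_nQ_{(i)})\circ P_i\geqslant c\,\kappa_nQ_l
\]
for some $c\in(0,1)$. So $a_{n+5}\geqslant a_n+c\kappa_n-C$, and therefore
\[
\kappa_{n+5}\leqslant(1-c)\,\kappa_n+2C .
\]
Since $\kappa_n\leqslant\log(2q_n)$ for $6\leqslant n\leqslant10$, the sequence $\kappa_n$ is bounded.
\end{proof}

\subsection{Concentration}

\begin{proposition}\label{p.conc}
Let $6\leqslant k\leqslant n$. Choose a site $j$ with law $w_n(E,\cdot)$, and let $B_k$ be the block of the $k$-partition of $s_n$ that contains it. For all $t>0$,
\[
\mathbb P\big(|\log w_n(B_k)+S_n-S_k|>t\big)\leqslant C\exp\Big(-\frac{c\,t^2}{n-k+t}\Big).
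\]
The same bound, with $k=6$, holds for $|\log w_n(E,j)+S_n|$. In particular, these random variables have mean $O(\sqrt{n-k+1})$.
\end{proposition}

\begin{proof}
As $w_n=\frac12(f_1^2+f_2^2)$, it suffices to prove the first bound when $j$ has law $f^2$ for a solution $f$ of norm one. The partitions become finer as $k$ decreases. So the conditional expectations $Y_k=\mathbb E(-\log f(j)^2\mid B_k)$, $k=n,\dots,6$, form a martingale. By Proposition~\ref{p.aperture},
\[
Y_k=-\log\|f\|^2_{B_k}+\Ent(f;B_k)=-\log\|f\|_{B_k}^2+S_k+O(1).
\]
Its increments are bounded, by \eqref{e.share}, and $Y_n=S_n+O(1)$. Azuma's inequality gives the required bound with $\|f\|^2_{B_k}$ in place of $w_n(B_k)$. To compare the two, note that $\|f\|_{B_k}^2\leqslant2w_n(B_k)$, and that the event $\|f\|_{B_k}^2<e^{-t}w_n(B_k)$ has probability at most $e^{-t}$.

Finally, $S_6=O(1)$ and $w_n(E,j)\leqslant w_n(B_6)$. Under the law $w_n$, the event $w_n(E,j)<e^{-t}w_n(B_6)$ has probability at most $q_6e^{-t}$. This gives the second statement.
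\end{proof}

By Lemma~\ref{l.model}, the vectors $\pi_i(p_k)$ and $w_{k+N}(B_i)$ are comparable. Hence the mean of $|\log\pi_i(p_k)+S_{k+N}-S_k|$ under $\pi(p_k)$ is also $O(\sqrt N)$. Thus
\begin{equation}\label{e.additive}
S_{k+N}-S_k=F_N(p_k)+O(\sqrt N)\qquad(k\geqslant6,\ N\geqslant1).
\end{equation}
The same argument and Lemma~\ref{l.local}(1) give
\begin{equation}\label{e.near}
S_n(E')=S_n(E)+O(\sqrt n)\qquad\text{for }E'\in I_n(E).
\end{equation}

\section{Typical energies}\label{s.typical}

\subsection{A cover of the spectrum}

We use the maximum norm on $\R^3$.

\begin{lemma}\label{l.sep}
Let $E\in\Sigma$ and $n\geqslant6$.
\begin{enumerate}
\item If $|x_n(E)|\leqslant2$, then $|x_n'(E)|\gtrsim\Delta_n(E)$.
\item There is $\vep_0=\vep_0(\lambda)>0$ such that, if $|p_k(E)-p_k(E')|<\vep_0$ for $0\leqslant k\leqslant n$, then $E'\in I_n(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
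In the basis of Lemma~\ref{l.local}(2), write $M_n=\frac{x_n}2I+\beta J+W$, with $W$ symmetric and traceless. Then $|x_n'|=2|\beta|\Delta_n$ and $1=\det M_n=x_n^2/4+\beta^2-\|W\|^2$. If $|x_n|\leqslant2$, then $\|W\|\leqslant|\beta|$. Since $M_{n-1}$ is bounded in this basis,
\[
\lambda\leqslant\|M_{n-1}M_n-M_nM_{n-1}\|\lesssim|\beta| .
\]
This proves (1).

By Lemmas~\ref{l.local}(2) and~\ref{l.adapted}, $x_n$ is bounded on the complex disc of radius $1/(8\Delta_n)$ around $E$. So $|x_n''|\lesssim\Delta_n^2$ on the disc of half that radius. Hence there is $c_1>0$ such that, for $l\geqslant6$,
\[
|x_l(E)|\leqslant2\ \text{ and }\ r:=|E'-E|\leqslant c_1/\Delta_l\quad\Longrightarrow\quad|x_l(E')-x_l(E)|\gtrsim r\Delta_l .
\]
Suppose that $r>1/(8\Delta_n)$. If $r>c_1/\Delta_7$, then $|p_0(E)-p_0(E')|=r\gtrsim1$. Otherwise, let $k$ be the largest integer in $[6,n]$ with $r\leqslant c_1/\Delta_{k+1}$. Then $r\Delta_k\gtrsim1$, by Lemma~\ref{l.adapted}. By (F1), the implication above applies with $l=k$ or $l=k+1$. It gives $|p_k(E)-p_k(E')|\gtrsim1$, and (2) follows.
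\end{proof}

Let $\cN_n\subset\Sigma$ be a maximal set such that $\max_{k\leqslant n}|p_k(E)-p_k(E')|\geqslant\vep_0$ for any two of its points. By Lemma~\ref{l.sep}, the intervals $I_n(E)$, $E\in\cN_n$, cover $\Sigma$. By \eqref{e.dos}, $\#\cN_n\gtrsim q_n$.

Let $X_\lambda$ be the closure of $\{p_k(E):E\in\Sigma,\ k\geqslant0\}$. It is compact and forward invariant. Every invariant probability measure on it is supported in $\Lambda$.

\begin{lemma}\label{l.count}
Let $g$ be continuous on $X_\lambda$ and let $t\in\R$. Suppose that the sets
\[
\cN_n(g,t)=\Big\{E\in\cN_n:\frac1n\sum_{k<n}g(p_k(E))\geqslant t\Big\}
\]
are non-empty for infinitely many $n$. Then some invariant probability measure $\eta$ on $X_\lambda$ has $\int g\,d\eta\geqslant t$ and entropy $h(\eta)\geqslant\limsup\frac1n\log\#\cN_n(g,t)$.
\end{lemma}

\begin{proof}
Average the empirical measures of the points $p_0(E)$, $E\in\cN_n(g,t)$. Take a weak limit $\eta$ along a subsequence that realizes the upper limit. These points form separated sets, so the entropy bound is the one in Misiurewicz's proof of the variational principle \cite[Theorem 8.6]{Wal}.
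\end{proof}

We say that a property holds for \emph{most} $E\in\cN_n$ if, for some $c>0$ and all large $n$, it fails for at most $e^{-cn}q_n$ of them. Lemma~\ref{l.count} and (F2) show that
\begin{equation}\label{e.card}
q_n\lesssim\#\cN_n\leqslant q_ne^{o(n)} .
\end{equation}
They also show that, for every continuous $g$ on $\cS_\lambda$ and every $\vep>0$,
\begin{equation}\label{e.birk}
\Big|\frac1n\sum_{k<n}g(p_k(E))-\int g\,dm\Big|<\vep\qquad\text{for most }E\in\cN_n .
\end{equation}

\subsection{Growth rates}

\begin{proposition}\label{p.rates}
There are constants $\chi\geqslant\log\varphi$ and $\sigma>0$ such that, for every $\vep>0$, most $E\in\cN_n$ satisfy
\begin{equation}\label{e.regular}
|\log\Delta_n(E)-n\chi|\leqslant\vep n,\qquad|S_n(E)-n\sigma|\leqslant\vep n .
\end{equation}
\end{proposition}

\begin{proof}
The sequence $S_k$ has bounded increments. Summing \eqref{e.additive} over $6\leqslant k<n$ therefore gives
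\[
\frac{S_n}n=\frac1n\sum_{k<n}\frac{F_N(p_k)}N+O(N^{-1/2})+O_N(1/n).
\]
By \eqref{e.birk}, for each $N$, most $E\in\cN_n$ satisfy $S_n/n=\frac1N\int F_N\,dm+O(N^{-1/2})$. By \eqref{e.card}, some $E$ satisfies this for two given values of $N$ at once. So the numbers $\frac1N\int F_N\,dm$ form a Cauchy sequence, and their limit $\sigma$ has the stated property. The same argument with Lemma~\ref{l.model} gives $\chi=\lim\frac1N\int A_N\,dm$.

We have $\chi\geqslant\log\varphi$ because $\Delta_n\gtrsim q_n$. Every block is split at least once in two consecutive levels, so \eqref{e.share} gives $w_n(E,j)\lesssim(1-c)^{n/2}$. Hence $\sigma>0$.
\end{proof}

\begin{proposition}\label{p.strict}
$\sigma<\log\varphi$.
\end{proposition}

\begin{proof}
Put $\Gamma_n=\log q_n-S_n$. Let $E\in\Sigma$ and $k\geqslant6$, and let $f$ be a solution of norm one on $s_{k+N}$. For the blocks $B_i$ of the $k$-partition, put $y_i=\|f\|_{B_i}^2$ and $z_i=\#B_i/q_{k+N}$. The chain rule gives
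\[
\log q_{k+N}-\Ent(f;[1,q_{k+N}])=\sum_iy_i\log\frac{y_i}{z_i}+\sum_iy_i\big(\log\#B_i-\Ent(f;B_i)\big).
\]
By Proposition~\ref{p.aperture}, this says that
\[
\Gamma_{k+N}-\Gamma_k=\sum_iy_i\log\frac{y_i}{z_i}+O(1),
\]
with an error independent of $N$. The sum is non-negative, and by Jensen's inequality it is at least $-2\log\sum_i\sqrt{y_iz_i}$. Moreover $y_i\lesssim\pi_i(p_k)$ by Lemma~\ref{l.model}, and $z_i\asymp1/q_{N+1}$. So there is $C_1>0$, independent of $k$ and $N$, such that
\begin{equation}\label{e.gain}
\Gamma_{k+N}-\Gamma_k\geqslant\max\{0,-2\log K_N(p_k)\}-C_1,\qquad K_N(p):=\sum_i\sqrt{\frac{\pi_i(p)}{q_{N+1}}} .
\end{equation}

At the point $p_*$ of Section~\ref{s.example}, the normal form is antidiagonal and $R_N$ is diagonal. Hence
\[
\pi_i(p_*)=\frac12\sum_{l=1}^2\frac{|P_ie_l|^2}{\sum_{i'}|P_{i'}e_l|^2},
\]
and Lemma~\ref{l.example} gives $K_{6r}(p_*)\to0$. Fix $N$ and a neighbourhood $O$ of $p_*$ on which $-2\log K_N>3C_1$.

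The point $p_*$ is periodic, so it lies in $\Lambda$ and $m(O)>0$. Apply \eqref{e.birk} to a bump function supported in $O$. There is $\beta>0$ such that, for most $E\in\cN_n$, we have $p_k(E)\in O$ for at least $\beta n$ values of $k<n$. We can then choose $\beta n/N-O_N(1)$ non-overlapping time intervals $[k,k+N]\subset[6,n]$ with $p_k\in O$. By \eqref{e.gain}, $\Gamma$ gains at least $2C_1$ on each of them, and loses at most $C_1$ on each complementary interval. So $\Gamma_n\geqslant C_1\beta n/N-O_N(1)$ for most $E$. Proposition~\ref{p.rates} gives $\log\varphi-\sigma\geqslant C_1\beta/N$.
\end{proof}

\section{Proof of Theorem~\ref{t.A}}\label{s.A}

Fix a small $\vep>0$. Call a pair $(E,j)\in\cN_n\times[1,q_n]$ \emph{regular} if $E$ satisfies \eqref{e.regular} and $|\log w_n(E,j)+n\sigma|\leqslant2\vep n$. By Propositions~\ref{p.conc} and~\ref{p.rates} and by \eqref{e.card}, there is $c(\vep)>0$ such that, for large $n$,
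\begin{equation}\label{e.irregular}
\sum_{(E,j)\text{ not regular}}w_n(E,j)\leqslant q_ne^{-c(\vep)n}.
\end{equation}
Each $E$ belongs to at most $e^{n(\sigma+2\vep)}$ regular pairs, because $w_n(E,\cdot)$ is a probability vector.

Let $Z_n(\theta)$ be the union of the intervals $I_n(E)$, $E\in\cN_n$, for which either $(E,j_n(\theta))$ is not regular or $\mu_\theta(I_n(E))<e^{-n(\sigma+3\vep)}$. Lemma~\ref{l.local}(3), \eqref{e.phase} and \eqref{e.irregular} give
\[
\int\mu_\theta(Z_n(\theta))\,d\theta\lesssim e^{-c(\vep)n}+\frac{\#\cN_n}{q_n}\,e^{-\vep n}.
\]
This is summable, by \eqref{e.card}. So, for almost every $\theta$ and $\mu_\theta$-almost every $E'$, we have $E'\notin Z_n(\theta)$ for all large $n$.

For such $E'$ and $n$, choose $E\in\cN_n$ with $E'\in I_n(E)$. Then $(E,j_n(\theta))$ is regular. The interval $I_n(E)$ has length at most $e^{-n(\chi-\vep)}$ and mass at least $e^{-n(\sigma+3\vep)}$. On the other hand, by Lemma~\ref{l.local}(1) and (3), the interval $I_n(E')$ has radius $\gtrsim e^{-n(\chi+\vep)}$ and mass $\lesssim e^{-n(\sigma-2\vep)}$. Hence both local dimensions of $\mu_\theta$ at $E'$ lie in
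\[
\Big[\frac{\sigma-2\vep}{\chi+\vep},\ \frac{\sigma+3\vep}{\chi-\vep}\Big].
\]
Letting $\vep\to0$ along a sequence, we conclude that $\mu_\theta$ is exact dimensional with dimension $\sigma/\chi$, for almost every $\theta$.

We argue in the same way for $\nu$. Discard the intervals $I_n(E)$ for which \eqref{e.regular} fails or $\nu(I_n(E))<e^{-\vep n}/q_n$. By \eqref{e.dos} and \eqref{e.card}, their total mass is summable in $n$. So $\nu$-almost every $E'$ avoids them for large $n$, and as above we obtain $d(\lambda)=\log\varphi/\chi$. By \eqref{e.near}, we also obtain $S_n(E')/n\to\sigma$ for $\nu$-almost every $E'$.

Put $D(\lambda)=\sigma/\log\varphi$. It lies in $(0,1)$ by Propositions~\ref{p.rates} and~\ref{p.strict}. Item (1) follows from Proposition~\ref{p.aperture}, and item (2) from $\sigma/\chi=D(\lambda)d(\lambda)$. \hfill$\square$

\section{Weak coupling}\label{s.B}

The constant in Lemma~\ref{l.spread} degenerates as $\lambda\to0$, but those in Lemma~\ref{l.adapted} do not. We use this to compare with $\lambda=0$. Throughout, $0<\lambda\leqslant1$, so that $X_\lambda\subset[-3,3]^3$.

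The map $\Phi(s,t)=(2\cos(s+t),2\cos s,2\cos t)$ semiconjugates the toral automorphism $(s,t)\mapsto(s+t,s)$ to $T$.

\begin{lemma}\label{l.limit}
Every limit of points of $X_\lambda$ as $\lambda\to0$ lies in the image of $\Phi$.
\end{lemma}

\begin{proof}
Such a limit lies on $\cS_0$. So the successive coordinates along its forward orbit have the form $x_k=\xi_k+\xi_k^{-1}$, with $\xi_k\in\mathbb C^*$ and $\xi_{k+1}=\xi_k\xi_{k-1}$. The numbers $\log|\xi_k|$ satisfy the Fibonacci recursion. By (F1), no two consecutive ones are non-zero. Hence they all vanish.
\end{proof}

\subsection{Solutions are almost flat}

\begin{proposition}\label{p.flat}
For every $\vep>0$ and all sufficiently small $\lambda$,
\[
w_n(E,j)\leqslant C(\vep)\,e^{-n(\log\varphi-\vep)}\qquad\text{for all }E\in\Sigma,\ n\geqslant6\text{ and }j .
\]
\end{proposition}

\begin{proof}
We claim that there is an absolute constant $K$ with the following property. For each $N\geqslant4$ and all sufficiently small $\lambda$, if $E\in\Sigma$ and $k\geqslant6$, then each block of the $k$-partition of $s_{k+N}$ or $s_{k+N-1}$ carries a share at most $K/q_N$ of the squared norm of any solution. Iterating the claim gives $w_n(E,j)\leqslant(K/q_N)^{\lfloor(n-6)/N\rfloor}$. The proposition follows by taking $N$ large.

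To prove the claim, use a $Q_k$-orthonormal basis. By Lemma~\ref{l.adapted}, the norms of $M_{k-1}$ and $M_k$ are at most an absolute constant $K_0$. The squared norm of $u_v$ on the $i$-th block is comparable to $|v_i|^2$, where $v_i=P_iv$, again with absolute constants. Let $q\geqslant q_N$ be the number of blocks. By compactness, it suffices to show that
\begin{equation}\label{e.flat}
|v_i|^2\leqslant\frac{K_1}q\sum_{i'=1}^q|v_{i'}|^2,
\end{equation}
with $K_1$ absolute, when $(U,V)$ is a limit of pairs $(M_{k-1},M_k)$ as $\lambda\to0$.

Such a pair has $\det(UV-VU)=0$, so it has a common complex eigenvector. The corresponding eigenvalues have modulus one, by Lemma~\ref{l.limit}. Thus every word in $U,V$ has trace in $[-2,2]$. The matrices also commute. Indeed, if the eigenline is not real, its conjugate is a second common eigenline. If it is real, both matrices are unipotent up to sign and triangular in the same basis.

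Let $l$ be a non-zero integer with $1\leqslant i+2l\leqslant q$. Put $P=P_{i+l}P_i^{-1}$ and $P'=P_{i+2l}P_{i+l}^{-1}$. In a Fibonacci word, the numbers of letters $a$ in two factors of equal length differ by at most one. Hence $P'=(UV^{-1})^eP$ with $|e|\leqslant1$. The Cayley--Hamilton identity $I=(\tr P)P-P^2$ now gives
\[
|v_i|\leqslant2|v_{i+l}|+K_0^2|v_{i+2l}| .
\]
At least $\lfloor(q-1)/4\rfloor$ values of $l$ are available. Squaring and averaging over them yields \eqref{e.flat}.
\end{proof}

\subsection{Few intervals are short}

\begin{proposition}\label{p.short}
For every $\vep>0$ there is $c>0$, independent of $\lambda$, such that the following holds for all sufficiently small $\lambda$. For large $n$, all but $e^{n(\log\varphi-c)}$ points $E\in\cN_n$ satisfy $\Delta_n(E)\leqslant e^{n(\log\varphi+2\vep)}$.
\end{proposition}

\begin{proof}
Let $m_0$ be the image of Haar measure under $\Phi$. Every invariant measure on the image of $\Phi$ lifts to the torus. So $m_0$ is the only one that can have entropy at least $\log\varphi$. The Lyapunov exponents of $m_0$ tangent to $\cS_0$ are $\pm\log\varphi$. The third exponent is zero, because $|\det DT|=1$. We can therefore fix $N$ such that the function $g=\frac1N\log\|DT^N\|$ satisfies $\int g\,dm_0<\log\varphi+\vep$.

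We claim that there is $c>0$ such that, for all small $\lambda$, every invariant probability $\eta$ on $X_\lambda$ with $\int g\,d\eta\geqslant\log\varphi+\vep$ has $h(\eta)\leqslant\log\varphi-2c$. Otherwise there are such measures $\eta_i$, with $\lambda_i\to0$ and $\liminf h(\eta_i)\geqslant\log\varphi$, converging weakly to some $\eta$. By Lemma~\ref{l.limit}, $\eta$ is supported in the image of $\Phi$. Near $[-3,3]^3$, the map $T$ agrees with a $C^\infty$ self-map of a compact manifold. For such maps the entropy is upper semicontinuous in the measure, by Newhouse's theorem \cite{New}. Hence $h(\eta)\geqslant\log\varphi$ and $\eta=m_0$. This contradicts the choice of $g$.

By the claim and Lemma~\ref{l.count}, for large $n$ the set $\cN_n(g,\log\varphi+\vep)$ has at most $e^{n(\log\varphi-c)}$ points. For any other $E\in\cN_n$, Lemma~\ref{l.sep}(1), (F1) and submultiplicativity give
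\[
\Delta_n(E)\lesssim\Big|\frac{dp_n}{dE}\Big|\lesssim\|DT^n(p_0)\|\leqslant C_N\exp\sum_{k<n}g(p_k)\leqslant C_Ne^{n(\log\varphi+\vep)}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{t.B}}

Fix $\vep>0$, and let $c\leqslant\vep$ be given by Proposition~\ref{p.short}. Take $\lambda$ so small that this proposition applies, and that Proposition~\ref{p.flat} applies with $c/2$ in place of $\vep$. By Lemma~\ref{l.local}(3), for every phase $\theta$ and every $E\in\Sigma$,
\begin{equation}\label{e.uniform}
\mu_\theta(I_n(E))\lesssim e^{-n(\log\varphi-c/2)} .
\end{equation}
So the intervals $I_n(E)$ around the exceptional points of Proposition~\ref{p.short} have total $\mu_\theta$-mass $O(e^{-cn/2})$. By the Borel--Cantelli lemma and Lemma~\ref{l.local}(1), $\mu_\theta$-almost every $E'$ satisfies $\Delta_n(E')\lesssim e^{n(\log\varphi+2\vep)}$ for all large $n$. Applying \eqref{e.uniform} at $E'$, we find that the lower local dimension of $\mu_\theta$ at $E'$ is at least
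\[
\frac{\log\varphi-\vep}{\log\varphi+2\vep}.
\]
The threshold for $\lambda$ does not depend on $\theta$, and $\vep$ is arbitrary. This proves the theorem. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{BIST} J. Bellissard, B. Iochum, E. Scoppola and D. Testard. Spectral properties of one-dimensional quasi-crystals. \emph{Comm. Math. Phys.} 125 (1989), 527--543.

\bibitem{Can} S. Cantat. Bers and H\'enon, Painlev\'e and Schr\"odinger. \emph{Duke Math. J.} 149 (2009), 411--460.

\bibitem{CQ} J. Cao and Y. Qu. Almost sure dimensional properties for the spectrum and the density of states of Sturmian Hamiltonians. \emph{Adv. Math.} 478 (2025), 110387.

\bibitem{Cas} M. Casdagli. Symbolic dynamics for the renormalization map of a quasiperiodic Schr\"odinger equation. \emph{Comm. Math. Phys.} 107 (1986), 295--318.

\bibitem{DEG} D. Damanik, M. Embree and A. Gorodetski. Spectral properties of Schr\"odinger operators arising in the study of quasicrystals. In \emph{Mathematics of Aperiodic Order}, Progr. Math. 309, Birkh\"auser, 2015, 307--370.

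\bibitem{DG09} D. Damanik and A. Gorodetski. Hyperbolicity of the trace map for the weakly coupled Fibonacci Hamiltonian. \emph{Nonlinearity} 22 (2009), 123--143.

\bibitem{DG12} D. Damanik and A. Gorodetski. The density of states measure of the weakly coupled Fibonacci Hamiltonian. \emph{Geom. Funct. Anal.} 22 (2012), 976--989.

\bibitem{DGY} D. Damanik, A. Gorodetski and W. Yessen. The Fibonacci Hamiltonian. \emph{Invent. Math.} 206 (2016), 629--692.

\bibitem{DKL} D. Damanik, R. Killip and D. Lenz. Uniform spectral properties of one-dimensional quasicrystals, III. $\alpha$-continuity. \emph{Comm. Math. Phys.} 212 (2000), 191--204.

\bibitem{DL} D. Damanik and D. Lenz. Uniform spectral properties of one-dimensional quasicrystals, I. Absence of eigenvalues. \emph{Comm. Math. Phys.} 207 (1999), 687--696.

\bibitem{JL} S. Jitomirskaya and Y. Last. Power law subordinacy and singular spectra, II. Line operators. \emph{Comm. Math. Phys.} 211 (2000), 643--658.

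\bibitem{JZ} S. Jitomirskaya and S. Zhang. Quantitative continuity of singular continuous spectral measures and arithmetic criteria for quasiperiodic Schr\"odinger operators. arXiv:1510.07086.

\bibitem{KKL} R. Killip, A. Kiselev and Y. Last. Dynamical upper bounds on wavepacket spreading. \emph{Amer. J. Math.} 125 (2003), 1165--1198.

\bibitem{KKT} M. Kohmoto, L. P. Kadanoff and C. Tang. Localization problem in one dimension: mapping and escape. \emph{Phys. Rev. Lett.} 50 (1983), 1870--1872.

\bibitem{KST} M. Kohmoto, B. Sutherland and C. Tang. Critical wave functions and a Cantor-set spectrum of a one-dimensional quasicrystal model. \emph{Phys. Rev. B} 35 (1987), 1020--1033.

\bibitem{Kus} S. Kusuoka. Dirichlet forms on fractals and products of random matrices. \emph{Publ. Res. Inst. Math. Sci.} 25 (1989), 659--680.

\bibitem{Last} Y. Last. Quantum dynamics and decompositions of singular continuous spectra. \emph{J. Funct. Anal.} 142 (1996), 406--445.

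\bibitem{MJP} N. Mac\'e, A. Jagannathan and F. Pi\'echon. Fractal dimensions of wave functions and local spectral measures on the Fibonacci chain. \emph{Phys. Rev. B} 93 (2016), 205153.

\bibitem{New} S. Newhouse. Continuity properties of entropy. \emph{Ann. of Math.} 129 (1989), 215--235.

\bibitem{OPRSS} S. Ostlund, R. Pandit, D. Rand, H. J. Schellnhuber and E. D. Siggia. One-dimensional Schr\"odinger equation with an almost periodic potential. \emph{Phys. Rev. Lett.} 50 (1983), 1873--1876.

\bibitem{SSV} M. Stadlbauer, S. Suzuki and P. Varandas. Thermodynamic formalism for random non-uniformly expanding maps. \emph{Comm. Math. Phys.} 385 (2021), 369--427.

\bibitem{Su87} A. S\"ut\H{o}. The spectrum of a quasiperiodic Schr\"odinger operator. \emph{Comm. Math. Phys.} 111 (1987), 409--415.

\bibitem{Su89} A. S\"ut\H{o}. Singular continuous spectrum on a Cantor set of zero Lebesgue measure for the Fibonacci Hamiltonian. \emph{J. Stat. Phys.} 56 (1989), 525--531.

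\bibitem{Wal} P. Walters. \emph{An Introduction to Ergodic Theory}. Graduate Texts in Mathematics 79, Springer, 1982.

\end{thebibliography}
\end{document}
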